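\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\clos}{clos}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\def\R{\mathbb R}
\def\HH{\mathcal H}
\def\BC{\mathbf C}
\def\e{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\setlength\parskip{5pt}
\title[A maximum principle with arbitrary singularities]{A strong maximum principle for minimal hypersurfaces with arbitrary singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

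\begin{abstract}
Two stationary codimension 1 integral $n$-varifolds with connected supports, tangent to each other at $\HH^{n-1}$-almost every common point, have disjoint or equal supports. Nothing is assumed about their singular sets. We deduce this from a structure theorem: the set along which one support leaves the other has an open dense subset which is an $(n-1)$-dimensional $C^1$ submanifold, and along it the tangent cones are unique and are different unions of half-hyperplanes. In particular, Wickramasekera's maximum principle remains true if the singular set is only assumed to contain no $(n-1)$-dimensional $C^1$ submanifold.
\end{abstract}

\maketitle

\section{introduction and main results}

Let $N$ be a smooth Riemannian manifold of dimension $n+1\geq 3$, not necessarily complete. If one smooth minimal hypersurface of $N$ lies on one side of another, then the two are tangent wherever they meet, and by the Hopf maximum principle they agree near every common point. We are concerned with what remains of this for stationary integral varifolds.

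Moschen \cite{Mo} and Simon \cite{S2} treated two singular area minimizing hypersurfaces. Solomon and White \cite{SW} (see also \cite{W1}) allowed one hypersurface to be an arbitrary stationary varifold, provided that the other is smooth. Ilmanen \cite{I} treated two stationary hypersurfaces with singular sets of locally finite $\HH^{n-2}$ measure. To our knowledge the strongest result so far is that of Wickramasekera \cite{Wi2}. Following him, we say that \emph{$\spt V_2$ lies locally on one side of $\reg V_1$} if each point of $\reg V_1\cap\spt V_2$ is the centre of a ball which $\spt V_1$ divides smoothly into two regions, and in which $\spt V_2$ stays in the closure of one of them. He proved that connected supports with this property are disjoint or equal if $\HH^{n-1}(\sing V_1)=0$.

The exponent $n-1$ cannot be raised, because of the following cones. A \emph{book} is a non-zero stationary cone $\sum q_i|H_i|$ in $\R^{n+1}$, where the $q_i$ are positive integers and the \emph{pages} $H_i$ are distinct open half-hyperplanes with a common boundary, the \emph{axis}. It is \emph{planar} if its support is a hyperplane. Two different books with the same axis can touch from one side.

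On the other hand, the hypothesis $\HH^{n-1}(\sing V_1)=0$ cannot at present be verified from tangent cones, since little is known about singular points with a tangent plane of higher multiplicity. In a general smooth metric, the set of such points is not even known to be $\HH^n$-null, and topology can accumulate at them \cite{DHLS}. In Euclidean space a recent preprint \cite{O} bounds its dimension by $n-1$, which is still not enough to apply \cite{Wi2}.

We show that no hypothesis on the singular sets is needed. Call $V_1$ and $V_2$ \emph{tangent} at a common point of their supports if, at that point, some tangent cone of $V_1$ and some tangent cone of $V_2$ have the same support.

\begin{theorem}[Strong maximum principle]\label{maxm}
Let $V_1$, $V_2$ be stationary integral $n$-varifolds on $N$ with connected supports. Suppose that the set of common points at which they are not tangent is $\HH^{n-1}$-null or, more generally, contains no non-empty $(n-1)$-dimensional $C^1$ submanifold. Then $\spt V_1$ and $\spt V_2$ are disjoint or equal.
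\end{theorem}

\begin{corollary}\label{corK}
Let $V_1$, $V_2$ be stationary integral $n$-varifolds on $N$ with connected supports. If
\begin{itemize}
\item[(i)] $\spt V_2$ lies locally on one side of $\reg V_1$, and
\item[(ii)] $\sing V_1\cap\spt V_2$ contains no non-empty $(n-1)$-dimensional $C^1$ submanifold,
\end{itemize}
then $\spt V_1$ and $\spt V_2$ are disjoint or equal.
\end{corollary}

Both statements follow from the next theorem, which applies to any two stationary varifolds. It says that every failure of the maximum principle is modelled on a pair of books.

\begin{theorem}[Structure of the contact set]\label{structure}
Let $V_1$, $V_2$ be stationary integral $n$-varifolds on $N$, and let
$$Z=\spt V_2\cap\clos\,(\spt V_1\setminus\spt V_2).$$
Then $Z$ has a relatively open dense subset $\Gamma$ with the following properties.
\begin{itemize}
\item[(a)] $\Gamma$ is an embedded $(n-1)$-dimensional $C^1$ submanifold of $N$.
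\item[(b)] For $j=1,2$ and $z\in\Gamma$, $V_j$ has a unique tangent cone $\BC_j(z)$ at $z$. It is a book with axis $T_z\Gamma$, and it depends continuously on $z$.
\item[(c)] For each $z\in\Gamma$, some page of $\BC_1(z)$ is not a page of $\BC_2(z)$.
\end{itemize}
\end{theorem}

\noindent
{\bf Remarks:} {\bf (1)} Corollary~\ref{corK} contains [\cite{Wi2}, Theorem 1.1]. Condition (ii) puts no bound on Hausdorff dimension. It holds, for example, whenever $\sing V_1$ has topological dimension at most $n-2$.

\noindent
{\bf (2)} The tangency hypothesis in Theorem~\ref{maxm} is plainly also necessary, and it involves only tangent cones. It holds if, at $\HH^{n-1}$-almost every common point, $V_1$ has a tangent plane of some multiplicity and $V_2$ has a tangent cone on one side of that plane.

\noindent
{\bf (3)} If two stationary supports meet, then their intersection contains an $(n-1)$-dimensional $C^1$ submanifold. Indeed, either $Z\neq\emptyset$, or the intersection is open in $\spt V_1$ and so contains a piece of $\reg V_1$. This strengthens [\cite{Wi2}, Theorem 3.2], by which the intersection has positive $\HH^{n-1}$ measure.

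\noindent
{\bf (4)} We do not prove that the support near a page of multiplicity $\geq2$ consists of smooth sheets up to $\Gamma$. We therefore leave open whether (ii) can be replaced by the absence of classical singularities in the literal sense of \cite{Wi1}.

\section{notation}

We use the terminology of \cite{A1}, \cite{S1}. From now on a \emph{stationary varifold} is integral and of codimension 1. We write $\spt V$ for $\spt\|V\|$, and $B_\rho=B_\rho(0)$. The letters $C,c$ denote positive constants which may change from line to line. A \emph{part} of a stationary varifold $V$ in an open set $G$ is its restriction to a relatively open and closed subset of $\spt V\cap G$. Parts are stationary in $G$.

We use the compactness, monotonicity and constancy theorems freely, together with the following standard facts.
\begin{itemize}
\item When stationary varifolds converge, their supports converge locally in Hausdorff distance.
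\item The components of a stationary support are relatively open.
\item A stationary cone is translation invariant along the subspace on which its density is maximal, called its \emph{spine}.
\item The points of $\spt V$ at which no tangent cone is a book form a set of dimension at most $n-2$ (see \cite{W2}).
\item A varifold with mass at most $C\rho^n$ in balls of radius $\rho$, which is stationary away from a closed $\HH^{n-1}$-null set, is stationary ([\cite{Wi2}, Section 5]).
\end{itemize}
A sequence of sets \emph{leaves} an open set $G$ if each compact subset of $G$ meets only finitely many of them. We pass to subsequences without comment.

\section{Connection to previous work}\label{previous}

We rely on three known theorems.

\begin{theorem}[\cite{SW}, \cite{W1}]\label{SW}
Suppose that a stationary support contains a point $p$ of a smooth hypersurface $\Sigma$ and lies, near $p$, on one side of $\Sigma$. Then the mean curvature vector of $\Sigma$ at $p$ does not point strictly into that side. If $\Sigma$ is minimal, then the support agrees with $\Sigma$ near $p$.
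\end{theorem}

\begin{theorem}[\cite{Wi2}, Theorems 3.2 and 1.1]\label{Wic}
Let $V_1$, $V_2$ be stationary varifolds.
\begin{itemize}
\item[(a)] If $\HH^{n-1}(\spt V_1\cap\spt V_2)=0$, then the supports are disjoint.
\item[(b)] If the supports are connected, $\spt V_2$ lies locally on one side of $\reg V_1$, and $\HH^{n-1}(\sing V_1)=0$, then the supports are disjoint or equal.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{SS}]\label{SS}
Consider a sequence of stable minimal hypersurfaces in a ball, for smoothly converging metrics, with bounded areas and with singular sets of dimension at most $n-7$. A subsequence converges, locally in Hausdorff distance, to a hypersurface of the same kind (possibly empty). Near regular points of the limit the convergence is smooth, with finite multiplicity.
\end{theorem}

Here is the plan of the proof of Theorem~\ref{structure}, with the sources of the ideas that we borrow. In Section~\ref{basic} we work near a point of $Z$ of least density, and compare the density ratios with a tilt excess $E$ that refers to an axis but to no particular book. Lemma~\ref{key} is a version of Simon's $L^2$ estimates for cylindrical cones \cite{S3}. In Section~\ref{walls} we interpose a stable hypersurface between the two supports, as Ilmanen \cite{I} did; the conformal change used for this is in the spirit of \cite{W3}. The result is a Hopf lemma, and the fact that $Z$ has no holes at scales where $E$ is much smaller than the squared distance to hyperplanes. (A different Hopf lemma for varifolds appears in \cite{HHW}.) In Section~\ref{start} we find such a scale, by a touching ball argument modelled on \cite{HS} and \cite{Wi1}. In Section~\ref{decay} we prove an inequality of \L ojasiewicz type, using the rotation field as in Allard's boundary theory \cite{A2}, and sum it in the usual way.

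Regularity theorems near books are known for pages of multiplicity 1 \cite{S3}, for stable varifolds \cite{Wi1}, \cite{MW}, and in density 2 under a separation hypothesis \cite{BMW}. In our setting the multiplicities are arbitrary, $V_1$ and $V_2$ need not be stable, and neither is known to be graphical over the pages.

\section{the basic estimates}\label{basic}

In Sections~\ref{basic}--\ref{decay} we put
$$V=V_1+V_2,\qquad S=\spt V_2,\qquad A=\spt V_1\setminus S,\qquad Z=S\cap\clos A,$$
and we fix an open set $U$ which meets $Z$. The restrictions of $V$ to $A$ and to $S$ are parts of $V$ in $N\setminus Z$.

\begin{lemma}\label{least}
Every non-empty relatively open subset of $Z$ has positive $\HH^{n-1}$ measure. The density of $V$ attains its minimum $Q$ over $Z\cap U$ at some point $z_0$, and $2Q$ is an integer.
\end{lemma}

\begin{proof}
If $\HH^{n-1}(Z\cap G)=0$ with $G$ open, then the restriction of $V$ to $A$ is stationary in $G$, and its support meets $S$ in $Z\cap G$. So $Z\cap G=\emptyset$ by Theorem~\ref{Wic}(a). In particular $V$ has a book as a tangent cone at some point of $Z\cap U$. At such points the density lies in $\frac12\mathbb Z$; let $Q$ be its least value there. The points of $Z\cap U$ of density $<Q$ form a relatively open set of dimension at most $n-2$, which must be empty.
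\end{proof}

\noindent
{\bf Charts.} Fix an orthonormal frame near $z_0$. For $p$ near $z_0$ and $r$ small, the \emph{chart} $(p,r)$ is $X\mapsto\exp_p(rX)$; we rotate it when convenient. Sets and varifolds keep their names in charts. On $B_{100}$ the rescaled metric is within $O(r^2)$ of the Euclidean one in each $C^k$ norm. Let $\mu$ and $\nu$ be the Euclidean weight and unit normal of $V$ in the chart. Then $c\rho^n\le\mu(B_\rho(X))\le C\rho^n$ for $X\in\spt V$, and for compactly supported vector fields $Y$,
\begin{equation}\label{fv}
\Big|\int\dv_VY\,d\mu\Big|\le Cr^2\int(|Y|+|DY|)\,d\mu .
\end{equation}
Write $\av{F}_{\xi,s}=s^{-n}\int F((X-\xi)/s,\nu)\,d\mu$. For $F=F(X)$ in $C^1_c$, and $\partial_v$ the derivative in $\xi$ in the direction $v$, \eqref{fv} gives
\begin{equation}\label{drift}
\begin{aligned}
s\,\partial_s\av F_{\xi,s}&=-\av{(X\cdot\nu)(\nu\cdot\nabla F)}_{\xi,s}+O(r^2\|F\|_{C^1}),\\
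s\,\partial_v\av F_{\xi,s}&=-\av{(v\cdot\nu)(\nu\cdot\nabla F)}_{\xi,s}+O(r^2|v|\|F\|_{C^1}).
\end{aligned}
\end{equation}
The same formulae hold for $V_1$, for $V_2$ and for parts of $V$. For a unit vector $u$ and fixed balls $B'\Subset B$, the mean value and Caccioppoli inequalities give
\begin{equation}\label{height}
\sup_{\spt V\cap B'}(u\cdot X)^2+\int_{B'}\big(1-(u\cdot\nu)^2\big)\,d\mu\le C\int_B(u\cdot X)^2\,d\mu+Cr^2 .
\end{equation}
If $\xi\in B_{10}$ represents $p'$ and $s\le1$, then the coordinates of the chart $(p',sr)$ agree with $(X-\xi)/s$ up to a rotation and an error $O(r^2)$ in $C^1$. So passing between these charts changes the scale invariant integrals below by $O(r^2)$.

\noindent
{\bf The quantities $M$, $D$, $E$, $a$.} Fix a smooth $\psi$ with $\psi'<0$ on $[0,1)$ and $\psi=0$ on $[1,\infty)$, such that $\Psi(X)=\psi(|X|^2)$ has integral 1 over hyperplanes through $0$. Define
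$$M(p,r)=\av\Psi_{0,1}+r-Q,\qquad D(p,r)=M(p,16r)-M(p,8r),$$
where the bracket is computed in the chart $(p,r)$. By \eqref{drift}, for small $r$ we have $r\partial_rM\ge2\av{|\psi'|(X\cdot\nu)^2}_{0,1}+r/2$. So $M$ increases with $r$, and
\begin{equation}\label{drop}
r+\int_{B_7}(X\cdot\nu)^2\,d\mu\le CD(p,r).
\end{equation}
A \emph{pair} is $(z,r)$ with $z\in Z$ close to $z_0$ and $r>0$ small. By Lemma~\ref{least} and monotonicity, $M\geq0$ on pairs, $M(z,r)\to0$ as $(z,r)\to(z_0,0)$, and $M(p,r)\le1/8$ for all $p$ near $z_0$ and all small $r$. Each iteration below starts from a pair $(z,r)$ as close to $(z_0,0)$ as we please and stays within distance $Cr$ of $z$, so these facts remain available.

Given an $(n-1)$-dimensional subspace $L$, write $X=x+y$ with $x\in L^\perp$, $y\in L$, and correspondingly $\nu=\nu_x+\nu_L$. Put
$$e_L=(x\cdot\nu)^2+|\nu_L|^2,\qquad h_u(\xi,s)=\av{\Psi\,(u\cdot X)^2}_{\xi,s}^{1/2}.$$
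For a pair $(z,r)$ define, in its chart,
$$E(z,r)=r+\min_L\int_{B_4}e_L\,d\mu,\qquad a(z,r)=\min_{|u|=1}h_u(0,1).$$
Unless stated otherwise, $L$ denotes a minimizer. If $E\to0$ along a sequence of pairs, then by \eqref{drift} every limit of $V$ in $B_4$ is a book with axis $\lim L$. It is planar if and only if $a\to0$.

\begin{lemma}\label{span}
Suppose that, in the chart of a pair $(z,r)$, there are points $z_1,\dots,z_{n-1}\in Z$ within $1/(10n)$ of the members of an orthonormal set. Then
$E(z,r)\le CD(z,r)+C\sum_jD(z_j,r)$.
\end{lemma}

\begin{proof}
Let $L$ be the span of the $z_j$. Since $z_j\cdot\nu=X\cdot\nu-(X-z_j)\cdot\nu$, we have $e_L\le C(X\cdot\nu)^2+C\sum_j((X-z_j)\cdot\nu)^2$ on $B_4$. Apply \eqref{drop}.
\end{proof}

The next lemma makes integrality quantitative. Estimates of this kind are familiar from Lipschitz approximation; compare the scalar mass estimate used in \cite{O}.

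\begin{lemma}\label{integer}
In the chart of a pair, $\av\Psi_{\xi,1}\le Q+CE$ for all $\xi\in L\cap B_2$.
\end{lemma}

\begin{proof}
Translate along $L$ so that $\xi=0$, and let $\varpi(X)=(t,y)\in\R^n$, where $t=|x|$. Let $\eta=(\eta_1,\eta')$ be a smooth vector field supported in the ball of radius 2 in $\R^n$, with $\eta_1$ odd and $\eta'$ even in $t$. Its lift $Y=\eta_1x/t+\eta'$ is smooth. With $\nu_t=x\cdot\nu/t$,
$$\dv_VY-\dv\eta=\Big(\frac{\eta_1}t-\partial_t\eta_1\Big)\nu_t^2+\frac{\eta_1}t|\nu_L|^2-\nu_t\,\nu_L\cdot(\nabla_y\eta_1+\partial_t\eta')-D_y\eta'(\nu_L,\nu_L).$$
By parity the first bracket is $O(t^2)$ and the second is $O(t)$. Hence
\begin{equation}\label{lift}
|\dv_VY-(\dv\eta)\circ\varpi|\le C\|\eta\|_{C^3}\,e_L ,
\end{equation}
and the $C^1$ norm suffices if $\eta$ is supported away from $t=0$.

Let $\sigma=\varpi_\#\mu$, and fix balls $B'\Subset B\Subset\{t>0\}$ inside the unit ball of $\R^n$. By \eqref{fv} and \eqref{lift}, $\nabla\sigma=\dv T$ in $B$ for a matrix valued measure $T$ of mass at most $CE$. Let $\sigma_1=\dv\dv\Delta^{-1}T$. Then $\sigma-\sigma_1$ is harmonic in $B$, and its gradient is $O(E)$ as a distribution. So it equals $c_0+O(E)$ on $B'$, for some constant $c_0$. Fix $\varphi\in C_c^\infty(B')$ with integral 1. Then $\int\varphi\,d\sigma=c_0+O(E)$. By the weak $(1,1)$ Calder\'on--Zygmund inequality, applied to mollifications of $T$, the Lebesgue density of $\sigma$ is $c_0+O(E)$ on at least two thirds of $B'$.

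The Jacobian of $\varpi$ on $V$ is $(1-\nu_t^2-|\nu_L|^2)^{1/2}$. By the area formula, $\sigma$ differs on $B'$ from an integer valued function by a measure of mass at most $CE$. Hence $\dist(c_0,\mathbb Z)\le CE$.

Extend $\varphi$ evenly in $t$. The even function $2\psi(t^2+|y|^2)-\varphi$ has integral zero, so it is the divergence of a fixed field $\eta$ as above. Thus $2\av\Psi_{0,1}=c_0+O(E)$ is within $CE$ of an integer. Since $\av\Psi_{0,1}\le Q+1/4$ and $2Q\in\mathbb Z$, the lemma follows.
\end{proof}

\begin{lemma}\label{key}
In the chart of a pair $(z,r)$, let $z'\in Z\cap B_2$, $\xi\in L\cap B_2$ and $|u|=1$. Then:
\begin{itemize}
\item[(i)] $M(z',r)\le CE$;
\item[(ii)] $|h_u(0,s)-h_u(0,1)|\le C_s\sqrt D$ for $s\le7$, and $|h_u(\xi,s)-h_u(0,1)|\le C_s\sqrt E$ for $s\le1$;
\item[(iii)] $a\,\dist(z',L)\le C\sqrt E$;
\item[(iv)] $a(z',sr)\ge a-C_s\sqrt E$ for $s\le1/4$.
\end{itemize}
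Here $a$, $D$, $E$ are evaluated at $(z,r)$, and $C_s$ depends on a positive lower bound for $s$.
\end{lemma}

\begin{proof}
(i) Write $z'=y'+v$ with $y'\in L$ and $v\perp L$. For $j=0,1$ put
$$\omega_j(X)=2\int_0^1t^j\,|\psi'|(|X-y'-tv|^2)\,dt .$$
Since $\psi'$ is bounded, $\omega_1\ge c\,\omega_0^2$. Also $\omega_1\ge c$ on $B_{1/2}(y')$. By \eqref{drift} and Young's inequality,
\begin{align*}
\av\Psi_{z',1}-\av\Psi_{y',1}&=\int\Big(\omega_0\,(v\cdot\nu)\,((X-y')\cdot\nu)-\omega_1(v\cdot\nu)^2\Big)d\mu+O(r^2)\\
&\le CE-\frac12\int\omega_1(v\cdot\nu)^2d\mu .
\end{align*}
Lemma~\ref{integer} now gives
\begin{equation}\label{simon}
M(z',r)+c\int_{B_{1/2}(y')}(v\cdot\nu)^2\,d\mu\le CE,
\end{equation}
and both terms on the left are non-negative.

(ii) Apply \eqref{drift} to $F=\Psi\,(u\cdot X)^2$, for which
$$\nu\cdot\nabla F=2\psi'(X\cdot\nu)(u\cdot X)^2+2\Psi(u\cdot X)(u\cdot\nu).$$
The derivative of $h_u(0,s)^2$ in $s$ is at most $C_s(q+h_u\sqrt q)$ in absolute value, with $q=D$, or with $q=E$ when $s\le 1$. The same bound with $q=E$ holds for derivatives along $L$. So $(h_u^2+q)^{1/2}$ has derivatives $O(\sqrt q)$.

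(iii) In the plane $L^\perp$ we have $|x\wedge v||\nu_x|\le|x\cdot\nu||v|+|x||v\cdot\nu|$. Since $1\le|\nu_x|+|\nu_L|$, it follows that
\begin{equation}\label{wedge}
|x\wedge v|^2\le C|v|^2e_L+C(v\cdot\nu)^2\quad\text{on }B_4 .
\end{equation}
Take $u$ orthogonal to $L$ and to $v$. Then \eqref{simon} and \eqref{wedge} give $|v|\,h_u(y',1/2)\le C\sqrt E$, and (ii) applies.

(iv) If $|v|>1/4$, then $a\le C\sqrt E$ by (iii), and there is nothing to prove. Otherwise \eqref{simon} allows us to continue the argument for (ii) along the segment from $y'$ to $z'$.
\end{proof}

\section{a stable wall, a Hopf lemma and the absence of holes}\label{walls}

\noindent
{\bf Definition:} A \emph{wall} for $V$ in an open set $G$ is a relatively closed minimal hypersurface $W\subset G$, with singular set of dimension at most $n-7$ and stable in each ball of $G$, such that $\HH^n(W\cap B_\rho(p))\le C\rho^n$ whenever $B_{2\rho}(p)\subset G$, and such that
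\begin{equation}\label{nocross}
W=\spt V\ \text{ near each point of }\ \reg W\cap\spt V .
\end{equation}

By \eqref{nocross}, a connected open piece of $\reg W$ is either disjoint from $\spt V$ or relatively open in it. If such a piece divides an open set in two, then the restrictions of $V$ to the open or closed regions on either side are therefore parts of $V$ in that set.

It follows that if stationary varifolds converge, then walls for them with a common constant $C$ subconverge to a wall for the limit. Indeed, by Theorem~\ref{SS} only \eqref{nocross} needs proof. Near a regular point of the limit hypersurface, split each varifold along one smoothly converging piece of its wall. The limits of the two parts are stationary and each lies on one side of the limit hypersurface, so Theorem~\ref{SW} applies to both.

\begin{lemma}\label{wall}
There are a neighbourhood $U_0$ of $z_0$ and a wall $W$ for $V$ in $U_0\setminus Z$ which meets every path in $U_0\setminus Z$ from $A$ to $S$.
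\end{lemma}

\begin{proof}
Let $g$ be the metric of $N$, and put $\phi=-\Lambda\dist^2(z_0,\cdot)$, $\tilde g=e^{2\phi}g$ and $f=n\phi$. Area for $g$ is area for $\tilde g$ with weight $e^{-f}$. At $z_0$ we have $\Ric_{\tilde g}+\Hess_{\tilde g}f=\Ric_g+2n\Lambda g$. Choose $\Lambda$ and $U_0$ so that $\Ric_{\tilde g}+\Hess_{\tilde g}f\ge\tilde g$ on $U_0$. In the rest of the proof we use $\tilde g$, and all integrals and perimeters carry the weight $e^{-f}$.

Let $\Omega\Subset\Omega'\Subset U_0\setminus Z$ be smooth open sets, and let $d_A$, $d_S$ be the distances to $A$, $S$. Take $\eta>0$ so small that the $4\eta$-neighbourhood of $\Omega'$ is compactly contained in $U_0\setminus Z$, and that $\{d_A\le4\eta\}$ and $\{d_S\le4\eta\}$ are disjoint in $\Omega'$. We claim that $d=d_A$ satisfies
\begin{equation}\label{super}
\Delta d-\nabla f\cdot\nabla d\le-d\quad\text{in }\Omega'\cap\{0<d<4\eta\}
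\end{equation}
in the viscosity sense, and hence \cite{Is} in the sense of distributions. The same will hold for $d_S$.

Let a smooth function $\vartheta$ touch $d$ from below at $p'$. Let $\gamma:[0,t]\to N$ be a shortest geodesic from $A$ to $p'$, starting at $p\in A$. For $v\in T_pN$, with parallel transport $v(s)$, let $\ell(v)$ be the length of $s\mapsto\exp_{\gamma(s)}v(s)$, and put $\Phi(\exp_pv)=\vartheta(\exp_{p'}v(t))-\ell(v)$. Then $\Phi\le0=\Phi(p)$ on $A$ near $p$. Moreover $\nabla\vartheta(p')=\gamma'(t)$, $\Hess\vartheta(\gamma'(t),\gamma'(t))\le0$ and $\nabla\Phi(p)=\gamma'(0)$. Take traces over the orthogonal complement of $\gamma'$. The second variation of length and Theorem~\ref{SW} give
$$\tr\Hess\vartheta(p')+\int_0^t\Ric(\gamma',\gamma')=\tr\Hess\Phi(p)\le\nabla f\cdot\gamma'(0).$$
So $\Delta\vartheta-\nabla f\cdot\nabla\vartheta\le-\int_0^t(\Ric+\Hess f)(\gamma',\gamma')\le-t$ at $p'$. This proves \eqref{super}.

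Choose $t_0\in(3\eta,4\eta)$ such that $\{d_A<t_0\}$ has finite perimeter in $\Omega'$. Let $R$ minimize perimeter among the subsets of $\Omega'$ which agree with this set outside $\Omega$, contain $\{d_A<\eta\}$ and miss $\{d_S<\eta\}$. Let $\chi=1-1_R$, and let $\zeta$ decrease smoothly from 1 to 0 on $[2\eta,3\eta]$. Testing \eqref{super} with $\zeta(d)$ times mollifications of $\chi$ gives
$$\eta\int\zeta(d)\chi+\int|\zeta'(d)|\chi\le\int\zeta(d)\,|D\chi| .$$
On the other hand, compare $R$ with $R\cup\{d<t\}$. For almost every $t\in(2\eta,3\eta)$ this gives $|D\chi|(\{d<t\})\le\int_{\{d=t\}}\chi$. Multiplying by $|\zeta'(t)|$ and integrating, we get $\int\zeta(d)|D\chi|\le\int|\zeta'(d)|\chi$. Hence $R$ contains $\{d_A<2\eta\}$, and likewise it misses $\{d_S<2\eta\}$.

Thus the constraints are inactive, and $\partial R\cap\Omega$ is locally minimizing and stable. It is disjoint from $\spt V$ and separates $A$ from $S$. For the area bound, replace $R$ inside a ball $B_\rho(p)$ by $\{d<t\}$ with $t\in(\eta,2\eta)$. The mass bounds for $V$ show that $\{d<2\eta\}\cap B_\rho(p)$ has volume at most $C\eta\rho^n$. So for a suitable $t$ this competitor has perimeter at most $C\rho^n$ in the closed ball, with $C$ independent of $\eta$ and $\Omega$. Hence $\partial R$ is a wall in $\Omega$. Let $\Omega$ exhaust $U_0\setminus Z$ and pass to a limit.
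\end{proof}

Fix this wall. Write $P=\{X_{n+1}=0\}=\R^n$, and let $\pi(X)=X'$ be the projection onto $P$.

\begin{lemma}\label{sheets}
Consider the charts of pairs $(z_k,r_k)$ with $r_k\to0$. Suppose that $Z$ leaves a convex open set $G$, and that $V$ converges in $G$ to the restriction of a book $\BC$. Let points $p_k\in W$ converge to $p\in G\cap\spt\BC$.
\begin{itemize}
\item[(i)] Near $p$, $\spt\BC$ is a hyperplane.
\item[(ii)] Suppose that $G\cap\spt\BC=G\cap P$. Then the $p_k$ lie on graphs in $W$ of functions $w_k\to0$ in $C^\infty_{\rm loc}(G\cap P)$. Let $V^\pm$ be the parts of $V$ in the closed regions above and below these graphs. We say that the graphs \emph{divide} $V$ if both parts have non-zero limits; these limits are then $q^\pm|P|$ with $q^\pm\geq 1$.
\item[(iii)] Suppose that the graphs divide $V$, and that $|X_{n+1}|\le Cb_k$ on $\spt V$ locally in $G$, where $b_k\to0$ and $r_k^2=o(b_k)$. Then $w_k/b_k$ converges locally smoothly to a harmonic function $w$. The measures $\pi_\#(X_{n+1}\mu^\pm)/(q^\pm b_k)$, where $\mu^\pm$ are the weights of $V^\pm$, converge to harmonic functions $m^\pm$. Moreover $m^-\le w\le m^+$, and
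$$\lim\pi_\#\big(|X_{n+1}/b_k-w\circ\pi|\,\mu\big)\le C(m^+-m^-).$$
\end{itemize}
If a point $p\in G$ is a limit both of points of $A$ and of points of $S$, then such $p_k$ exist, and in case {\rm(ii)} they can be chosen so that the graphs divide $V$.
\end{lemma}

\begin{proof}
The walls converge to a wall $W'\ni p$ for $\BC$. By \eqref{nocross} and Theorem~\ref{Wic}(b), $W'=\spt\BC$ near every common point of these sets. A non-planar book has an $(n-1)$-dimensional singular set, so (i) holds. In case (ii), $G\cap P$ is a simply connected smooth component of $W'$, so (ii) follows from Theorem~\ref{SS} and the constancy theorem.

For the last assertion, take points of $A$ and of $S$ converging to $p$. The segments joining them meet $W$. In a small cylinder about $p$, $W$ consists of finitely many ordered graphs. By Lemma~\ref{wall} the two points cannot lie in the same component of their complement, so one of the graphs has them in opposite closed regions.

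For (iii), we claim that each point of a compact subset of $G\cap P$ is within $Cb_k$ of $\spt V^+$ and of $\spt V^-$. Otherwise, rescaling about such points by the distance in question gives a non-zero stationary varifold supported in $P$ which misses the unit ball, contrary to the constancy theorem. Since $|Dw_k|\le1$, the claim gives $|w_k|\le Cb_k$ locally, and elliptic estimates give the harmonic limit $w$. For $\zeta=\zeta(X')$,
\begin{equation}\label{green}
\dv_V(X_{n+1}\nabla\zeta-\zeta e_{n+1})=X_{n+1}\big(\Delta\zeta-D^2\zeta(\nu',\nu')\big),
\end{equation}
where $\nu'=\pi(\nu)\to0$ in $L^2$. So $m^\pm$ are harmonic. The inequalities hold because $\pm(X_{n+1}-w_k\circ\pi)\ge0$ on $\spt V^\pm$.
\end{proof}

\begin{lemma}[Hopf lemma]\label{hopf}
Let $z\in Z$ be near $z_0$, and suppose that $M(z,r)\le Cr^\alpha$ for some $\alpha\in(0,1]$ and all small $r$. Then $V$ has a unique tangent cone $\BC$ at $z$. Suppose that $\BC$ is a book, that $G$ is a convex open cone such that $G\cap\spt\BC$ is an open half-hyperplane $H$, and that $Z$ leaves $G$ in the charts $(z,r)$ as $r\to0$. Then along no sequence $r\to0$ is a point of $H$ a limit both of points of $A$ and of points of $S$.
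\end{lemma}

\begin{proof}
We have $\sum_{i\geq 0} D(z,2^{-i}r)^{1/2}\le Cr^{\alpha/2}$. By \eqref{drift} and \eqref{drop}, the integrals of Lipschitz functions in the chart $(z,r)$ therefore converge at the rate $r^{\alpha/2}$. So $\BC$ is unique. Apply this to a cut-off of $\dist(\cdot,\spt\BC)$ and use the lower mass bound. It follows that $\spt V$ lies locally within $Cr^{3\beta}$ of $\spt\BC$, where $3\beta=\alpha/(2n+2)$.

Rotate so that $H=P\cap\{X_1>0\}$. On the cone $\mathcal K=\{X'\neq0:X_1\ge\delta|X'|\}$ put
$$\varphi=X_1^{1+\beta}-(\delta|X'|)^{1+\beta}.$$
Fix $\delta>0$ so small that $\Delta\varphi\ge c|X'|^{\beta-1}$ on $\mathcal K$. Fix also a small ball $B\Subset G$ centred at $e_1$, on which $\varphi\circ\pi\ge c$.

Call a graph in $W$ over $\mathcal K\cap\{1/4\le|X'|\le2\}$, in the chart $(z,r)$, \emph{admissible} if its $C^2$ norm is at most $r^{2\beta}$, and if $\spt V\cap B$ has a point strictly above it and a point on or below it. For all small $r$, an admissible graph continues to one which is admissible at scale $r/2$. Indeed, along any sequence $r\to0$, admissible graphs extend by Lemma~\ref{sheets} to dividing graphs which are $O(r^{3\beta})$ in $C^2_{\rm loc}(H)$, and the part of $V$ strictly above them converges to a positive multiple of $|H|$.

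Suppose that the last assertion of the lemma fails. By constancy, $e_1$ is then a limit of points of both $A$ and $S$, so Lemma~\ref{sheets} gives dividing graphs. By \eqref{nocross} these cannot meet both $A$ and $S$. So, after a reflection if necessary, they are admissible at arbitrarily small scales $r_0$. Continuing inwards we obtain, in the chart $(z,r_0)$, a minimal graph $w$ over $\mathcal K\cap\{|X'|\le2\}$ with
$$|D^jw|\le Cr_0^{2\beta}|X'|^{1+2\beta-j}\qquad(j=0,1,2).$$
Let $\Sigma$ be the portion of $\spt V$ near $H$ which lies strictly above this graph, over $\mathcal K\cap\{|X'|\le1\}$. Then $\Sigma\cup\{0\}$ is compact, and $\Sigma$ meets $2^{-i}B$ for every $i\geq1$.

For small $\e>0$ we have $X_{n+1}-w\ge\e\varphi$ on $\Sigma\cap\{|X'|=1\}$. On $\Sigma\cap2^{-i}B$, on the other hand, $X_{n+1}-w=O(2^{-i(1+2\beta)})$ while $\varphi\ge c2^{-i(1+\beta)}$. Hence
$$t=\sup_\Sigma\big(\varphi-(X_{n+1}-w)/\e\big)>0 .$$
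The supremum is attained at a point where $\varphi>t$, and this point lies over the interior of $\mathcal K\cap\{|X'|\le1\}$. There the graph of $w+\e(\varphi-t)$ touches $\Sigma$ from below. The minimal surface operator of this graph at that point is $\e(\Delta\varphi+o(1)|X'|^{\beta-1})$, where $o(1)\to0$ as $r_0,\e\to0$. This is positive, contrary to Theorem~\ref{SW}.
\end{proof}

\noindent
{\bf Definition:} A pair $(z,r)$ is \emph{exposed} if there is $p\in A$ with $\dist(p,z)\le r$ and $\dist(p,Z)\ge r/2$.

\begin{lemma}[No holes]\label{noholes}
Let $(z_k,r_k)$ be exposed pairs with $E/a^2\to0$, and rotate their charts so that $L$ is fixed. Then $Z\to L$ locally in Hausdorff distance in $B_2$, and every limit of $A$ contains a page of the limit book within $B_2$. For fixed $s\le1/4$ and large $k$, all the pairs $(z',sr_k)$ with $z'\in Z\cap B_1$ are exposed.
\end{lemma}

\begin{proof}
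Let $V\to\BC$, a book with axis $L$, and let $Z\to Z_\infty$ in $B_2$. By Lemma~\ref{key}(iii), $Z_\infty\subset L$. Since the pairs are exposed, the restriction of $V$ to $A$ has a non-zero stationary limit in $B_2\setminus Z_\infty$. By constancy its support contains a page, and this gives the last two assertions. The limit of $V_2$ also contains a page. So each point of $L\cap B_2$ is a limit of points of both $A$ and $S$.

Suppose that $y_0\in L\cap B_2\setminus Z_\infty$, and let $G$ be a small ball about $y_0$. By Lemma~\ref{sheets}(i), $\BC$ is planar. Let $b_k$ be the minimum of $h_u(0,1)$ over unit vectors $u\perp L$, and rotate so that it is attained at $e_{n+1}$. Then $b_k\to0$, $\spt\BC=P$ and $E=o(b_k^2)$. By Lemma~\ref{key}(ii), for fixed $\xi\in L\cap B_2$ and $s\le1$,
\begin{equation}\label{twosided}
h_{e_{n+1}}(\xi,s)\le(1+o(1))b_k,\qquad \min_{u\perp L}h_u(\xi,s)\ge(1-o(1))b_k .
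\end{equation}
By the first inequality and \eqref{height}, Lemma~\ref{sheets}(iii) applies in $G$. The same inequality shows that $m^\pm=0$ on $L$. So the non-negative harmonic function $m^+-m^-$ vanishes identically. Hence $w=0$ on $L$, and $X_{n+1}/b_k-w\circ\pi\to0$ in $L^1(\mu)$ near $y_0$, and therefore in $L^2(\mu)$.

Let $u_k$ be the unit vector in the direction of $e_{n+1}-b_k\nabla w(y_0)$. Then $u_k\perp L$ and $h_{u_k}(y_0,s)\le(Cs+o(1))b_k$. For small $s$ this contradicts \eqref{twosided}.
\end{proof}

\section{finding a scale at which $V$ resembles a book}\label{start}

\begin{proposition}\label{first}
There are exposed pairs $(z_k,r_k)\to(z_0,0)$ with $E/a^2\to0$.
\end{proposition}

\begin{proof}
Suppose instead that
\begin{equation}\label{contra}
E\ge ca^2\quad\text{for all exposed pairs near }(z_0,0).
\end{equation}
Along any sequence of pairs tending to $(z_0,0)$, $V$ subconverges to a cone $\BC$ of density $Q$, because $M\to0$. Every limit of $Z$ lies in the spine of $\BC$. Exposed pairs exist arbitrarily near $(z_0,0)$: take $p\in A$ near $z_0$ and a point of $Z$ nearest to $p$.

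\noindent
{\bf Step 1:} \emph{Some limit of exposed pairs is planar.} By \eqref{contra}, no such limit is a non-planar book. Suppose that every such limit $\BC$ has a spine of dimension at most $n-2$. The restriction of $V$ to $A$ converges to a non-zero varifold $\BC_A\le\BC$. It is stationary off the spine of $\BC$, and hence everywhere. Its tangent planes contain $X$ and that spine, so by \eqref{drift} it is a cone invariant along the spine. Its support therefore contains a ray orthogonal to the spine from each point of the spine.

Fix $s\in(0,1/4]$. By compactness, each exposed pair $(z,r)$ close enough to $(z_0,0)$ now has the following property: $Z\cap\clos B_r(z)$ is covered by at most $Cs^{2-n}$ balls $B_{sr}(z')$, with $z'\in Z\cap \clos B_r(z)$ and $(z',sr)$ exposed. Here $C=C(n)$. Take $s$ with $Cs\le1/2$ and iterate. This gives $\HH^{n-1}(Z\cap B_r(z))=0$, contrary to Lemma~\ref{least}.

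\noindent
{\bf Step 2:} \emph{A touching ball.} Take exposed pairs with a planar limit, and let $p_k\in A$ be the points in the definition. Replace $z_k$ by a point of $Z$ nearest to $p_k$, and $r_k$ by $\dist(p_k,Z)$. After a rotation, $p_k=e_1$ and $V\to Q|P|$. By constancy the limit of $A$ contains $P\cap B_1(e_1)$. Now multiply $r_k$ by factors tending to zero sufficiently slowly. Then $V\to Q|P|$ still, and $e_1$ is still a limit of points of $A$. Because of the touching ball about $p_k$, $Z$ leaves $G=\{X_1>0\}$ in the charts $(z_k,t_kr_k)$, for any choice of $t_k\in(0,1]$. The same is true in the charts $(z_k,tr_k)$ for fixed $k$ as $t\to0$.

Let $\mathfrak h_k(t)=h_{e_{n+1}}(0,t)$ in the chart $(z_k,r_k)$. Choose $\delta_k\to0$ with
$$\mathfrak h_k(1)+M(z_k,16r_k)^{1/2}=o(\delta_k),$$
and let $I_k=(\rho_k,1]$ be the largest interval of this form on which $\mathfrak h_k\le\delta_k$. For any $t_k\in I_k$ we have $V\to Q|P|$ in the charts $(z_k,t_kr_k)$. If $A$ meets $B_{1/10}(e_1)$ in these charts, then its limit contains $G\cap P$, so it also meets $B_{1/10}(e_1)$ at all scales between $t_k/2$ and $t_k$. By induction on dyadic scales, for large $k$ the set $A$ meets $B_{1/10}(e_1)$ in the chart $(z_k,tr_k)$ for every $t\in I_k$. All these pairs are then exposed.

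\noindent
{\bf Step 3:} \emph{There is $C$ such that $a^2\le CD$ at $(z_k,tr_k)$, for all large $k$ and all $t\in I_k$.} Otherwise $D=o(a^2)$ along some sequence of these pairs. Work in their charts, rotated by $o(1)$ so that $a=h_{e_{n+1}}(0,1)$. By Lemma~\ref{key}(ii) and \eqref{height}, $|X_{n+1}|\le Ca$ on $\spt V\cap B_6$ and $\int_{B_6}|\nu'|^2d\mu\le Ca^2$. On $P\cap B_5$ take weak limits
$$\frac{\pi_\#(X_{n+1}\mu)}{Qa}\to m,\qquad\frac{\pi_\#(X_{n+1}^2\mu)}{a^2}\to\omega,\qquad\frac{\pi_\#(\nu'\otimes\nu'\,\mu)}{a^2}\to T .$$
Here $m$ and $\omega$ are bounded functions, and $T$ is a positive semidefinite matrix of measures. On the half disc $G\cap P\cap B_5$, Lemma~\ref{sheets} with $b_k=a$ also gives $w$ and $m^\pm$.

By \eqref{drift} and $D=o(a^2)$, the functions $m$, $m^\pm$ are homogeneous of degree 1, and $\omega$ is homogeneous of degree 2. Extend them by homogeneity. By \eqref{green}, $m$ is harmonic, and hence linear. The minimality of $e_{n+1}$ gives $\av{\Psi X_{n+1}X_i}_{0,1}=0$ for $i\le n$, so $m=0$. The function $m^+-m^-$ is non-negative, harmonic and homogeneous of degree 1 in a half-space, so it is a multiple of $X_1$. The last inequality of Lemma~\ref{sheets}(iii) now gives first $|w|=|w-m|\le CX_1$, and then
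\begin{equation}\label{trace}
\omega\le CX_1\quad\text{on }G\cap P\cap B_5 .
\end{equation}

Let $\zeta=\zeta(X')$. Using the fields $X_{n+1}^2\nabla\zeta-2\zeta X_{n+1}e_{n+1}$ and $\zeta X_{n+1}^2e_1$ in \eqref{fv}, we obtain
$$\Delta\omega=2\tr T,\qquad\Big|\int\omega\,\partial_1\zeta\Big|^2\le4\int|\zeta|\,\omega\int|\zeta|\,dT_{11}.$$
The inequality shows that $\partial_1\sqrt\omega\in L^2_{\rm loc}$, with $|\partial_1\sqrt\omega|^2\le T_{11}$. By \eqref{trace}, $\sqrt\omega$ vanishes at $X_1=0$ on almost every line parallel to $e_1$. Let $\varrho=e^{-|X'|^2/2}$. Homogeneity, and the Gaussian Poincar\'e inequality on half-lines, give
$$\frac12\int_P\varrho\,\Delta\omega=\int_P\varrho\,\omega\le\int_P\varrho\,|\partial_1\sqrt\omega|^2 .$$
But $|\partial_1\sqrt\omega|^2\le T_{11}\le\tr T=\frac12\Delta\omega$ in $B_5$, and the outer terms are homogeneous. So equality holds throughout, and $T_{jj}=0$ for $2\le j\le n$. With $L$ the span of $e_2,\dots,e_n$, this says that $\int_{B_4}|\nu_L|^2d\mu=o(a^2)$. Together with \eqref{drop} it gives $E=o(a^2)$, contrary to \eqref{contra}.

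\noindent
{\bf Step 4:} \emph{Conclusion.} Let $r=tr_k$ with $t\in I_k$. Use Lemma~\ref{key}(i), then \eqref{height} with $L$ inside the best approximating hyperplane, and then Step 3:
$$M(z_k,r/8)\le CE(z_k,r/8)\le C\big(a(z_k,r)^2+r\big)\le CD(z_k,r).$$
Since $D(z_k,r)\le M(z_k,16r)-M(z_k,r/8)$, iteration gives
$$M(z_k,16tr_k)\le Ct^\alpha M(z_k,16r_k)\qquad(t\in I_k),$$
with $C$ and $\alpha>0$ independent of $k$. Summing Lemma~\ref{key}(ii) over dyadic scales, we find that $\mathfrak h_k=o(\delta_k)$ on $I_k$. Hence $\rho_k=0$ for large $k$.

Fix such a $k$. Then $M(z_k,r)=O(r^\alpha)$ and $a(z_k,r)\to0$ as $r\to0$. So the tangent cone at $z_k$ is supported on a hyperplane, which is close to $P$. All of it is a limit of points of $S$, and by Step 2 its intersection with $G$ contains a limit of points of $A$. This contradicts Lemma~\ref{hopf}.
\end{proof}

The books found in this way may be almost planar. We now pass to a point at which they do not degenerate.

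\begin{lemma}\label{select}
There are constants $a_0,\theta>0$, a point $z_*\in Z\cap U$ and exposed pairs $(z_j,r_j)$, $j\geq 1$, such that
$$\theta\le r_{j+1}/r_j\le1/16,\quad\dist(z_*,z_j)<r_j,\quad a(z_j,r_j)\ge4a_0,\quad E(z_j,r_j)\le4^{-j}.$$
In particular $M(z_*,r)=O(r^\alpha)$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Fix a large integer $J$, and let $s_i=2^{-i}$ for $4\le i<J+4$. Let $(z,r)$ be exposed, with $E\le\delta a^2$. If $\delta=\delta(J)$ is small, then by Lemma~\ref{noholes} there is a Borel map $y\mapsto z(y)$ from $L\cap B_1$ to $Z$ with $|z(y)-y|\le2^{-J-10}/n$, and all the pairs $(z',s_ir)$ with $z'\in Z\cap B_1$ are exposed. By Lemma~\ref{key}(i),
$$\sum_iD(z(y),s_ir)\le M(z(y),r)\le CE .$$
Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $L$, and let $e_0=0$. By translation invariance of Lebesgue measure,
$$\int_{L\cap B_{1/2}}\sum_i\sum_{l=0}^{n-1}D\big(z(y+s_ie_l),s_ir\big)\,dy\le CE .$$
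So for some $y$ and $i$ the inner sum is at most $CE/J$. By Lemma~\ref{span}, the pair $(z',r')=(z(y),s_ir)$ has $E(z',r')\le CE/J$. We choose $J$ so that this is at most $E/4$.

By Lemma~\ref{key}(iv), $a(z',r')\ge a-C_J\sqrt E\ge a/2$ if $\delta$ is small. So $E\le\delta a^2$ holds again for the new pair. Iterate, starting from a pair given by Proposition~\ref{first}. The total loss in $a$ is at most $2C_J\sqrt E\le a/2$, and the centres converge to a point $z_*$ as stated. Finally $M(z_*,r_j)\le C4^{-j}$ by Lemma~\ref{key}(i).
\end{proof}

\section{Decay near a non-planar book}\label{decay}

Constants may now depend on $a_0$. Fix a small $\sigma=\sigma(n)>0$. By Lemma~\ref{noholes} there is $\e_0>0$ such that every exposed pair $(z,r)$ with $a\ge a_0$ and $E\le\e_0^2$ has the following two properties: each point of $L\cap B_{3/2}$ is within $\sigma$ of $Z$, and $(z',r/32)$ is exposed for all $z'\in Z\cap B_1$. For such $z'$, Lemmas~\ref{span} and \ref{key}(iii) then give
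$$E(z',r/32)\le C\sup\{M(z'',r/2):z''\in Z,\ \dist(z'',z')\le r/16\}.$$
Since $M$ is monotone, iterating this and using Lemma~\ref{key}(i) at the initial scale proves the following, with $C$ independent of $i$.

\begin{itemize}
\item[$(\star)$] \emph{Let $(z,r)$ be exposed, with $a\ge2a_0$ and $E=\e^2$ sufficiently small. Let $z'\in Z\cap B_1$, $i\geq 1$ and $r_l=32^{-l}r$. If $a(z',r_l)\ge a_0$ for $1\le l<i$, then $(z',r_i)$ is exposed and $E(z',r_i)\le C\e^2$.}
\end{itemize}

\noindent
By Lemma~\ref{key}(iv), $a$ drops by at most $C\e$ at each step. So the condition in $(\star)$ holds at least as long as $r_i\ge\e^2r$.

\begin{proposition}\label{loj}
Let $\gamma=1/(n+3)$. Let $(z,r)$ be exposed, with $a\ge2a_0$ and $E$ sufficiently small. If $D(z,r)\le E(z,r)^{2-\gamma}$, then $E(z,r/32)\le E(z,r)/2$.
\end{proposition}

\begin{proof}
Work in the chart $(z,r)$. Put $\e^2=E$ and $\eta=\e^{2-\gamma}$. Then $\sqrt D\le\eta$ and $r^2\le\e^4$. By \eqref{drop} and Lemma~\ref{key}(i),
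\begin{equation}\label{allscales}
\int_{B_{6s}(z')}((X-z')\cdot\nu)^2\,d\mu\le C\e^2s^{n+2}\qquad(z'\in Z\cap B_2,\ s\le s_0:=1/16).
\end{equation}

\noindent
{\bf Step 1:} \emph{$Z\cap B_2$ lies within $C\eta$ of an $(n-1)$-dimensional subspace $L'$ which is $C\e$-close to $L$.}

Consider the $L^\perp$-valued moment $\mathfrak m(\xi,s)=s\av{x\Psi}_{\xi,s}$. On $\R^n$ the radial function $\Psi-2^n\Psi(2\,\cdot)$ has integral zero, so it is the Laplacian of a smooth radial function $\zeta$ supported in the closed unit ball. Regard $\zeta$ as a radial function on $\R^{n+1}$. Then
$$\dv_V\nabla\zeta=\Psi-2^n\Psi(2\,\cdot)+O((X\cdot\nu)^2),\qquad\dv_V(X_i\nabla\zeta-\zeta e_i)=X_i\dv_V\nabla\zeta .$$
So \eqref{fv} and \eqref{allscales} give $|\mathfrak m(z',s)-\mathfrak m(z',s/2)|\le Cs\e^2$. Summing over dyadic scales,
\begin{equation}\label{centre}
|\mathfrak m(z',s_0)|\le C\e^2\qquad(z'\in Z\cap B_2).
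\end{equation}

Put $f(y)=\mathfrak m(y,s_0)$ for $y\in L\cap B_2$. Repeat the last computation with $\zeta((X-y)/s_0)$ and its derivatives in $y$, now using \eqref{lift} to estimate the error. This gives
$$\mathfrak m(y,s_0/2)=f(y)+O(\e^2)\quad\text{in }C^2(L\cap B_2).$$
Next apply \eqref{drift} and \eqref{drop}, about the origin and between the scales $1$ and $1/2$, to $x\Psi((X-y)/s_0)$ and its derivatives in $y$. This gives
$$\mathfrak m(y/2,s_0/2)=\tfrac12f(y)+O(\eta)\quad\text{in }C^2(L\cap B_2).$$
Hence $|D^2f(y)|\le\frac12|D^2f(y/2)|+C\eta$, and so $|D^2f|\le C\eta$. Also $f(0)=O(\e^2)$ by \eqref{centre}, and $Df=O(\e)$ by \eqref{drift}.

Let $z'=y+v\in Z\cap B_2$ with $v\perp L$. By Lemma~\ref{key}(iii), $|v|\le C\e$. By \eqref{drift},
$$\partial_v\mathfrak m(y,s_0)=\partial_v\mathfrak m(0,s_0)+O(\e^2)=-\Lambda v+O(\e^2),\qquad\Lambda=\av{\Psi\,\nu_x\otimes\nu_x}_{0,s_0}.$$
By \eqref{wedge} and Lemma~\ref{key}(ii), $\Lambda\ge c$ on $L^\perp$. The second derivatives of $\mathfrak m(\cdot,s_0)$ are bounded, so \eqref{centre} gives $v=\Lambda^{-1}Df(0)y+O(\eta)$. Let $L'$ be the graph of $\Lambda^{-1}Df(0)$.

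From now on $x$ denotes the projection orthogonal to $L'$. We have $\int_{B_4}e_{L'}\,d\mu\le C\e^2$.

\noindent
{\bf Step 2:} \emph{For $\delta=\eta/\e$ and $\delta\le s\le s_0$,}
\begin{equation}\label{noncon}
\int_{B_{1/2}\cap\{|x|<2s\}}\big(s^{-2}(x\cdot\nu)^2+|\nu_{L'}|^2\big)\,d\mu\le C\e^2s .
\end{equation}

We first show that each $y\in L'\cap B_{3/4}$ is within $\delta/(100n)$ of $Z$. It is within $2\sigma$ of $Z$ to begin with. Suppose that it is within $32^{-i}$ of $z'\in Z$, where $i\geq 1$ and $32^{-i}\ge\delta/(100n)$. By $(\star)$, in the chart $(z',r_i)$ each point of the minimizing subspace in $B_{3/2}$ is within $\sigma$ of $Z$. By Step 1 it is then within $\sigma+C\e$ of $L'$. These two planes have the same dimension, so they are $C(n)\sigma$-close at that scale. Hence $\dist(y,Z)\le C(n)\sigma32^{-i}\le32^{-i-1}$, and the claim follows by induction.

Now let $y\in L'\cap B_{1/2}$. Choose points of $Z$ within $\delta/(100n)$ of $y$ and of the points $y+se_l$, where the $e_l$ form an orthonormal basis of $L'$. These points satisfy \eqref{allscales}. Since they are within $C\eta\le C\e s$ of $L'$, the same bound holds on $B_{4s}(y)$ for their projections onto $L'$. As in Lemma~\ref{span}, the integrand of \eqref{noncon} therefore has integral at most $C\e^2s^n$ over $B_{4s}(y)$. Covering by $Cs^{1-n}$ such balls proves \eqref{noncon}.

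\noindent
{\bf Step 3:} Let $\vartheta$ be the polar angle of $x$, let $\lambda=\e^{1/(n+2)}$, and fix a small $s>0$. \emph{For small $\e$, the values of $\vartheta$ on $\spt V\cap B_{1/2}\cap\{|x|\ge s\}$ lie in at most $C_s$ arcs of length $C_s\lambda$.}

Let $X_0$ be a point of this set, and let $F=\Psi((X-X_0)/\lambda)$. Then $\av F_{0,1}\ge c\lambda^n$. For $y\in L'\cap B_1$ and $t\in[1/2,1]$, \eqref{drift} gives $|\av F_{y,t}-\av F_{0,1}|\le C\e/\lambda=C\lambda^{n+1}$. So each ball $B_\lambda(y+tX_0)$ has mass at least $c\lambda^n$. The centres of these balls fill a region of area at least $cs$ in the half-hyperplane $\vartheta=\vartheta(X_0)$, at distance at least $s/2$ from $L'$. Hence the wedge $B_2\cap\{|\vartheta-\vartheta(X_0)|\le C\lambda/s\}$ has mass at least $cs$. At most $C/s$ such wedges can be pairwise disjoint, and the claim follows.

\noindent
{\bf Step 4:} By Step 3 there is a smooth periodic function $\kappa(\vartheta)$ with $\kappa'=1$ on these arcs, $|\kappa'|\le1$ and $|\kappa|\le C_s\lambda$. Let $\chi(|x|)$ increase from 0 to 1 on $[\delta,2\delta]$, with $|\chi'|\le2/\delta$. Consider
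$$Y=\chi\,\Psi(2X)\,\kappa(\vartheta)\,\partial_\vartheta ,$$
where $\partial_\vartheta$ is the Killing field of rotation about $L'$. The $C^1$ norm of $Y$ is bounded. With $\tau=(x\cdot\nu)^2/|x|^2+|\nu_{L'}|^2$, we have
$$\big|\dv_VY-\chi\Psi(2X)\kappa'\tau\big|\le C|\kappa|\big(|\chi'||x\cdot\nu|+|X\cdot\nu|\big).$$
By \eqref{noncon} and the Cauchy--Schwarz inequality, $\int_{B_{1/2}}|\chi'||x\cdot\nu|\,d\mu\le C\e\delta=C\eta$. By \eqref{drop}, $\int_{B_{1/2}}|X\cdot\nu|\,d\mu\le C\eta$. Therefore
$$\Big|\int\chi\Psi(2X)\kappa'\tau\,d\mu\Big|\le C_s\lambda\eta+Cr^2=o(\e^2),$$
because $\gamma<1/(n+2)$. Summing \eqref{noncon} over dyadic scales shows that the region $\{\delta\le|x|\le s\}$ contributes at most $Cs\e^2$ to this integral in absolute value. On $\spt V\cap B_{1/2}\cap\{|x|\ge s\}$ we have $\chi=\kappa'=1$ and $\tau\ge e_{L'}$. Using \eqref{noncon} once more for $\{|x|<s\}$, we obtain
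$$\int_{B_{1/8}}e_{L'}\,d\mu\le(Cs+o(1))\e^2 ,$$
with $C$ independent of $s$. Thus $E(z,r/32)\le r/32+(Cs+o(1))\e^2$. Since $r\le\e^2$, the proposition follows on choosing first $s$ and then $\e$ small.
\end{proof}

\begin{proposition}\label{regular}
Let $(z,r)$ be exposed, with $a\ge4a_0$ and $E$ sufficiently small. Then $Z\cap B_r(z)$ has properties {\rm(a)} and {\rm(b)} of Theorem~\ref{structure}. For each of its points $z'$, the pairs $(z',32^{-i}r)$, $i\geq 1$, are exposed, and $E/a^2\to0$ along them.
\end{proposition}

\begin{proof}
Let $r_i=32^{-i}r$, write $a_i$, $D_i$, $E_i$ for the values at $(z',r_i)$, and put $p=2-\gamma$. By Lemma~\ref{key}(iv), $a_1\ge3a_0$. As long as $a_1,\dots,a_i\ge2a_0$, statement $(\star)$ shows that $(z',r_i)$ is exposed, that $E_i\le CE$, and that $E_{i+1}\le CE_i$. So Proposition~\ref{loj} gives
$$E_{i+1}^p\le\tfrac12E_i^p+CD_i .$$
Put $\Phi_i=M(z',16r_i)+c_1E_i^p$, with $c_1>0$ small. Then $\Phi_i-\Phi_{i+1}\ge c(D_i+E_i^p)$, and $\Phi_{i+1}\le CE_i$ by Lemma~\ref{key}(i). Considering separately the cases $\Phi_{i+1}\ge\Phi_i/2$ and $\Phi_{i+1}<\Phi_i/2$, we get $\Phi_i-\Phi_{i+1}\ge c\,\Phi_i^p$. Therefore
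$$\sqrt{D_i}\le C(\Phi_i-\Phi_{i+1})\,\Phi_i^{-p/2}\le C\big(\Phi_i^{\gamma/2}-\Phi_{i+1}^{\gamma/2}\big).$$
By Lemma~\ref{key}(ii), $|a_{i+1}-a_i|\le C\sqrt{D_i}$. Since $\Phi_1\le CE$ is small, $a_i$ never falls below $2a_0$. Hence $E_i\to0$ and $\sum_i\sqrt{D_i}$ converges, both uniformly in $z'$. This proves the last assertion.

Apply \eqref{drift} and \eqref{drop} to $V_1$ and to $V_2$. In the charts $(z',t)$ they converge as $t\to0$, uniformly in $z'$, to cones $\BC_1(z')$ and $\BC_2(z')$. These cones are therefore continuous in $z'$. Their sum is a non-planar book, with an axis $L(z')$ that depends continuously on $z'$. By constancy each summand is a book with the same axis.

By Lemma~\ref{noholes}, $Z$ converges to $L(z')$ in the charts $(z'_k,t_k)$ whenever $z_k'\in Z$, $z'_k\to z'$ and $t_k\to0$. So all short secants of $Z$ near $z'$ are almost parallel to $L(z')$. Thus, in coordinates near $z'$, $Z$ is the graph of a Lipschitz function over a relatively closed subset of a disc in $L(z')$.

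This subset contains a neighbourhood of the centre. Otherwise a small ball in its complement would touch it at the projection of some $z''\in Z$, and $Z$ could not blow up at $z''$ to all of $L(z'')$. Finally, the graph has tangent plane $L(z'')$ at each of its points $z''$, so the function is $C^1$.
\end{proof}

\section{strong maximum principle: proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $\Gamma$ be the set of points of $Z$ near which $Z$ has properties (a), (b) and (c). It is relatively open. We must show that it meets every open set $U$ which meets $Z$.

Take $z_*\in Z\cap U$ and the pairs $(z_j,r_j)$ from Lemma~\ref{select}. For large $j$, Proposition~\ref{regular} applies to $(z_j,r_j)$ and gives (a) and (b) near $z_*$. By its last assertion and Lemma~\ref{noholes}, some blow-up of $A$ at $z_*$ contains, within $B_2$, a page $H$ of $\BC_1(z_*)+\BC_2(z_*)$. Since $A\subset\spt V_1$, $H$ is a page of $\BC_1(z_*)$.

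We have $M(z_*,r)=O(r^\alpha)$, and $Z$ blows up at $z_*$ to the axis. So Lemma~\ref{hopf} applies, with $G$ a thin open wedge about $H$. It shows that $H$ is not a page of $\BC_2(z_*)$. The supports of the cones vary continuously, so (c) holds near $z_*$. Thus $z_*\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maxm}]
By Theorem~\ref{structure}(b) and (c), the varifolds are not tangent at any point of $\Gamma$. By (a) and the hypothesis, $\Gamma$ is empty, and therefore so is $Z$. Thus the closed set $\spt V_1\cap\spt V_2$ is open in $\spt V_1$. By symmetry it is also open in $\spt V_2$. Both supports are connected, so this set is either empty or equal to both.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corK}]
By (i) and Theorem~\ref{SW}, the supports agree near each point of $\reg V_1\cap\spt V_2$. So every common point at which the varifolds are not tangent lies in $\sing V_1\cap\spt V_2$. By (ii), Theorem~\ref{maxm} applies.
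\end{proof}

\end{document}
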